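\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\II}{\mathcal{I}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\Sing}{\mathcal{S}}
\newcommand{\res}{\mathbin{\llcorner}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\fl}{fl}
\DeclareMathOperator{\spn}{span}

\begin{document}

\title{The classification of $3$-uniform measures and a sharp Minkowski bound for the singular set of a uniform measure}
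\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Nimer proved that the singular set of an $n$-uniform measure in $\RR^d$ has Hausdorff dimension at most $n-3$. We prove the endpoint estimate: the singular set is $(n-3)$-rectifiable, and its part in any ball of radius $R$ is covered by $C(n,d)(R/\rho)^{n-3}$ balls of radius $\rho\le R$.

For $n=3$ we classify the measures themselves, in every codimension. Each $3$-uniform measure is supported on a cone over finitely many parallel round $2$-spheres of equal radius. In particular, it is either flat or has exactly one singular point.
\end{abstract}

\section{Introduction}

A non-zero Radon measure $\mu$ in $\RR^d$ is $n$-uniform if there is $c>0$ such that $\mu(B(x,r))=cr^n$ for all $x\in\supp\mu$ and $r>0$. These measures are the blow-ups in Preiss' rectifiability theorem \cite{P}, and they serve as local models for measures with well-behaved density ratios. A point of the support is singular if the tangent measure there is not flat, that is, not a multiple of $\HH^n$ on an $n$-plane. We write $\Sing_\mu$ for the set of singular points.

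Preiss showed that $n$-uniform measures are flat when $n\le2$. Kowalski and Preiss \cite{KoP} showed that in codimension one the only other support is, up to isometry,
\begin{equation}\label{KP}
\{x_4^2=x_1^2+x_2^2+x_3^2\}\times\RR^{n-3}.
\end{equation}
In higher codimension the support is a real analytic variety \cite{KiP}. Nimer \cite{N2} constructed infinitely many $3$-uniform cones, proved that every $3$-uniform cone is a cone over a union of round $2$-spheres, and classified these cones in $\RR^5$. The starting point of this paper is the following bound.

\begin{theorem}[Nimer \cite{N1}]
If $\mu$ is $n$-uniform in $\RR^d$ and $3\le n\le d$, then $\dim_{\HH}\Sing_\mu\le n-3$.
\end{theorem}

We replace the dimension bound by a scale-invariant estimate at the critical exponent.

\begin{theorem}\label{main}
Let $3\le n\le d$. There is $C=C(n,d)$ such that for every $n$-uniform measure $\mu$ in $\RR^d$, every $x\in\RR^d$ and all $0<\rho\le R$, the set $\Sing_\mu\cap B(x,R)$ is covered by $C(R/\rho)^{n-3}$ balls of radius $\rho$. In particular,
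\[
\HH^{n-3}(\Sing_\mu\cap B(x,R))\le CR^{n-3}.
\]
Moreover, $\Sing_\mu$ is contained in countably many Lipschitz graphs of dimension $n-3$.
\end{theorem}

The example \eqref{KP} shows that both estimates are sharp up to the value of $C$. The main point is that $C$ depends neither on the measure nor on the ball, which the analyticity of the support does not provide. The covering bound also holds for the larger set of points at which $\mu$ is quantitatively non-flat at scale $\rho$ (Theorem \ref{packing}).

For $n=3$, Theorem \ref{main} bounds the total number of singular points. The optimal bound is one, and it follows from a complete classification. Call a set $\Xi=\{\xi_1,\dots,\xi_M\}\subset\RR^{d-3}$ \emph{admissible} if, for every $i$,
\[
|\xi_i|^2=1-\tfrac1M\qquad\text{and}\qquad
\{M\ip{\xi_i}{\xi_j}:1\le j\le M\}=\{M-1,M-3,\dots,1-M\}.
\]
This is a form of the distance symmetry condition of \cite{N2}. Put
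\[
\CC_\Xi=\{(y,\sqrt M\,|y|\,\xi):y\in\RR^3,\ \xi\in\Xi\}.
\]
For $M=1$ this is a plane, and for $M=2$ it is the Kowalski--Preiss cone.

\begin{theorem}\label{class}
A measure in $\RR^d$ is $3$-uniform if and only if, after an isometry, it is a positive multiple of $\HH^3\res\CC_\Xi$ for an admissible $\Xi$. In particular, a non-flat $3$-uniform measure has exactly one singular point, and it is conical about that point.
\end{theorem}

The ``if'' part is Nimer's construction. The new assertions are that there are no other cones and that there are no non-conical examples. We do not decide whether every $n$-uniform measure is conical about some point when $n\ge4$ and $d\ge n+2$.

The uniformity of the constant in Theorem \ref{main} has a consequence for more general measures. A Radon measure is \emph{$n$-asymptotically optimally doubling} if $\mu(B(x,tr))/\mu(B(x,r))\to t^n$ as $r\to0$, uniformly for $t\in[\frac12,1]$ and $x$ in compact subsets of $\supp\mu$. Its singular set consists of the points of the support at which some tangent measure is not flat.

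\begin{corollary}\label{aod}
If $\mu$ is $n$-asymptotically optimally doubling in $\RR^d$, $3\le n\le d$, then every bounded subset of $\Sing_\mu$ has upper Minkowski dimension at most $n-3$.
\end{corollary}

Badger and Lewis \cite{BL} proved this for $d=n+1$. For Hausdorff dimension bounds in higher codimension, see \cite{N3}.

Here is the plan of the proofs. Section \ref{base} treats $n=3$. We classify the cones by evaluating a Laplace transform at complex null vectors. We then use Preiss' expansion of moments to isolate the first order at which a measure differs from its tangent at infinity. The displacement at this order satisfies a linear and a quadratic equation, and positive definiteness shows that they are incompatible. For a flat tangent at infinity the corresponding rigidity is due to Preiss; Pigati \cite{Pi} recently gave another proof of that case by studying a limiting displacement.

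Section \ref{general} treats all $n$. The covering argument follows the philosophy of Cheeger--Naber \cite{CN} and Naber--Valtorta \cite{NV}. Their arguments rest on a monotonicity formula, whereas here the density ratio is constant and detects nothing. Our substitute is Theorem \ref{fluct}: as the scale varies, the rescalings of $\mu$ at a point change by a definite amount only a bounded number of times.

\section{Preliminaries}

\subsection{Tangent measures and uniform measures}

We normalize $n$-uniform measures by $c=\omega_n$, the volume of the unit ball of $\RR^n$, and write $\Sigma=\supp\mu$. The facts in this paragraph are standard; see \cite{P,De} and \cite[Section 2]{N1}. We have $\mu=\HH^n\res\Sigma$, and uniformity is equivalent to
\begin{equation}\label{gauss}
\int e^{-s|z-x|^2}\,d\mu(z)=(\pi/s)^{n/2}\qquad(x\in\Sigma,\ s>0).
\end{equation}
Let $\UU$ be the set of normalized $n$-uniform measures in $\RR^d$ whose support contains $0$. Fix a metric inducing weak convergence of Radon measures. Then $\UU$ is compact, and convergence in $\UU$ implies local Hausdorff convergence of the supports.

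For $x\in\Sigma$ and $r>0$ put
\[
\mu_{x,r}(A)=\omega_n\,\frac{\mu(x+rA)}{\mu(B(x,r))}.
\]
A measure $\nu\in\UU$ is \emph{conical} if $\nu_{0,r}=\nu$ for all $r$. We write $\fl(\nu)$ for the distance from $\nu$ to the set of flat elements of $\UU$.

\begin{theorem}[Preiss \cite{P}; see also \cite{De}]\label{preiss}
Let $\mu$ be $n$-uniform in $\RR^d$.
\begin{enumerate}
\item[(a)] If $n\le2$, then $\mu$ is flat.
\item[(b)] For $x\in\Sigma$, the measures $\mu_{x,r}$ converge to conical measures $\mu^x$ as $r\to0$ and $\mu^\infty$ as $r\to\infty$. The second limit does not depend on $x$.
\item[(c)] There is $\eta_0=\eta_0(n,d)>0$ such that $\mu$ is flat whenever $\fl(\mu^\infty)\le\eta_0$.
\item[(d)] For every polynomial $p$, the function $s^{n/2}\int p(z)e^{-s|z|^2}d\mu(z)$ has an asymptotic expansion, to all orders, in integer powers of $s$ as $s\downarrow0$.
\end{enumerate}
\end{theorem}

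Part (d) is \cite[Theorem 3.6(1)]{P} when $0\in\Sigma$. For any other position of the origin, take $x\in\Sigma$, write $e^{-s|z|^2}=e^{-s|z-x|^2}e^{-2s\ip{x}{z-x}-s|x|^2}$, and expand the second factor in $s$. The remainder after $q$ terms contributes $O(s^{(q-\deg p)/2})$.

\begin{theorem}[Nimer {\cite[Section 2 and Theorem 3.1]{N2}}]\label{nimer}
Let $n=3$. A conical $\nu\in\UU$ is $\HH^3$ restricted to the cone over a set $\Omega\subset S^{d-1}$ which is a finite union of disjoint round $2$-spheres and satisfies
\begin{equation}\label{arch}
\HH^2(\Omega\cap B(x,r))=\pi r^2\qquad(x\in\Omega,\ 0<r\le2).
\end{equation}
Conversely, $\HH^3$ restricted to the cone over any such $\Omega$ is $3$-uniform.
\end{theorem}

\subsection{Persistence of non-flatness}

For $\eta,\rho>0$ define
\[
\BB_\mu(\eta,\rho)=\{x\in\Sigma:\fl(\mu_{x,r})\ge\eta\text{ for all }r\ge\rho\}.
\]
The next lemma is a version of Preiss' connectedness argument; compare \cite[Section 4]{N1}.

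\begin{lemma}\label{gap}
For every $\eta>0$ there is $\eta'=\eta'(n,d,\eta)>0$ such that $\fl(\mu_{x,\rho})\ge\eta$ implies $x\in\BB_\mu(\eta',\rho)$. In particular, there is $\eta_1=\eta_1(n,d)>0$ such that $\Sing_\mu\subset\BB_\mu(\eta_1,\rho)$ for all $\rho>0$.
\end{lemma}

\begin{proof}
We may assume $\eta\le\eta_0$. If the first claim fails, there are $\mu^j\in\UU$ and $\rho_j\le r_j$ with $\fl(\mu^j_{0,\rho_j})\ge\eta$ and $\fl(\mu^j_{0,r_j})\to0$. Increasing $\rho_j$, we may assume $\fl(\mu^j_{0,r})<\eta$ for $2\rho_j\le r\le r_j$. Along a subsequence, $\mu^j_{0,\rho_j}$ tends to a non-flat $\nu\in\UU$. No dilate of $\nu$ is flat, so $r_j/\rho_j\to\infty$. Hence $\fl(\nu_{0,R})\le\eta_0$ for all $R\ge2$, contradicting Theorem \ref{preiss}(c). For the second claim, note that $\fl(\mu^x)>\eta_0$ at a singular point, because $\mu^x$ is its own tangent at infinity.
\end{proof}

\subsection{Polynomials and positive definite functions}

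The Fischer inner product of two real polynomials is $(p,q)=(p(\partial)q)(0)$. Homogeneous polynomials of different degrees are orthogonal, and $(p,\ip{x}{\cdot}^k)=k!\,p(x)$ if $p$ is homogeneous of degree $k$.

Let $P_l$ be the Legendre polynomials. We use the Funk--Hecke formula in the following form: the mean of a spherical harmonic $Y$ of degree $l$ over the circle $\{\theta'\in S^2:\ip{\theta}{\theta'}=c\}$ is $P_l(c)Y(\theta)$. We also need two classical facts.

\begin{lemma}\label{classical}
\begin{enumerate}
\item[(a)] If $w\in L^1(0,1)$, $0<\lambda<1$ and $\int_0^1t^{2q}w\,dt=O(\lambda^{2q})$ as $q\to\infty$, then $w=0$ almost everywhere on $(\lambda,1)$.
\item[(b)] Let $f=\sum b_lP_l$ on $[-1,1]$, with $b_l\ge0$ and $\sum b_l<\infty$. If $f$ is smooth on an interval $(c_0,1]$, then all its derivatives at $1$ are non-negative.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) By its Laurent series, the function $\int_0^1w(t)(\zeta-t^2)^{-1}dt$ extends analytically to $|\zeta|>\lambda^2$. Apply Stieltjes inversion.

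(b) Each $P_l$ is a convex combination of Chebyshev polynomials $T_j$. So $f(\cos\varphi)=\sum a_j\cos j\varphi$ with $a_j\ge0$ summable. This Fourier transform of a positive measure is smooth near $\varphi=0$, and hence $\sum a_jj^q<\infty$ for all $q$. By Markov's inequality we may differentiate $f=\sum a_jT_j$ term by term, and $T_j^{(q)}(1)\ge0$.
\end{proof}

\section{The base case: classification of 3-uniform measures}\label{base}

Throughout this section $n=3$.

\subsection{Conical measures}

Let $\Omega\subset S^{d-1}$ be a finite union of disjoint round $2$-spheres, and put $\sigma=(4\pi)^{-1}\HH^2\res\Omega$. Condition \eqref{arch} says that
\begin{equation}\label{unif}
\text{for every $x\in\Omega$, the image of $\sigma$ under $z\mapsto\ip xz$ is $\tfrac12dt$ on $[-1,1]$.}
\end{equation}

\begin{proposition}\label{cones}
Up to orthogonal maps, the conical elements of $\UU$ are exactly the measures $\HH^3\res\CC_\Xi$ with $\Xi$ admissible.
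\end{proposition}

\begin{proof}
Write $\Omega=S_1\cup\dots\cup S_M$, where $S_j=\{\xi_j+\kappa_j\theta:\theta\in E_j,\ |\theta|=1\}$, $E_j$ is a $3$-dimensional subspace, $\xi_j\perp E_j$ and $|\xi_j|^2=1-\kappa_j^2$. Let $\pi_j$ be the orthogonal projection onto $E_j$. By Archimedes' theorem, the image of $\sigma\res S_j$ under $\ip{x}{\cdot}$ has mass $\kappa_j^2$ and is uniformly distributed on the interval
\begin{equation}\label{interval}
\ip{x}{\xi_j}+\kappa_j|\pi_jx|\,[-1,1].
\end{equation}

Assume \eqref{unif}, so that $\sum\kappa_j^2=1$. Extend $\ip{\cdot}{\cdot}$ bilinearly to $\mathbb C^d$, and consider the entire function $\Phi(x)=\int e^{\ip xz}d\sigma(z)$. For real unit vectors $\theta\in E_i$ we have
\[
\Phi(\tau(\xi_i+\kappa_i\theta))=\frac{\sinh\tau}{\tau}.
\]
By analytic continuation this holds for all $\theta\in E_i\otimes\mathbb C$ with $\ip\theta\theta=1$. Let $w\in E_i\otimes\mathbb C$ be non-zero with $\ip ww=0$, and let $w'$ be the multiple of $\bar w$ with $2\ip w{w'}=1$. Taking $\theta=w/(\kappa_i\tau)+\kappa_i\tau w'$ and letting $\tau\to0$ gives $\Phi(w)=1$. The same holds for every multiple of $w$, so
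\[
\sum_j\kappa_j^2e^{a_j\tau}\frac{\sinh(b_j\tau)}{b_j\tau}=1\quad(\tau\in\mathbb C),
\qquad a_j=\ip w{\xi_j},\quad b_j^2=\kappa_j^2\ip{\pi_jw}{\pi_jw}.
\]
The functions $e^{a\tau}$ and $e^{a\tau}/\tau$, $a\in\mathbb C$, are linearly independent. Hence $\sum_{b_j=0}\kappa_j^2e^{a_j\tau}=1$. Setting $\tau=0$ shows that all $b_j$ vanish. Since the coefficients are positive, all $a_j$ vanish too.

This holds for every null vector $w\in E_i\otimes\mathbb C$. Therefore $\xi_j\perp E_i$ for all $i,j$, and $|\pi_jy|=\lambda_{ij}|y|$ on $E_i$ for some $\lambda_{ij}\in[0,1]$. For $x\in S_i$ the interval \eqref{interval} thus has length $2\kappa_i\kappa_j\lambda_{ij}$, and \eqref{unif} gives $\kappa_j\le\kappa_i\lambda_{ij}$. Exchanging $i$ and $j$, we find $\kappa_i=\kappa_j=M^{-1/2}$ and $\lambda_{ij}=1$, so $E_i=E_j$.

For parallel spheres of radius $M^{-1/2}$, condition \eqref{unif} holds if and only if, for every $i$, the intervals
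\[
I_{ij}=\ip{\xi_i}{\xi_j}+[-1/M,1/M],\qquad1\le j\le M,
\]
tile $[-1,1]$. This is admissibility. Both directions now follow from Theorem \ref{nimer}.
\end{proof}

\subsection{The expansion at infinity}

Let $\mu$ be a non-flat $3$-uniform measure. We do not assume that $0\in\Sigma$. By Proposition \ref{cones} and Theorem \ref{preiss}(c), we may assume that $\mu^\infty=\HH^3\res\CC$, where $\CC=\CC_\Xi$ and $M\ge2$. It suffices to show that some translate of $\Sigma$ lies in $\CC$. Indeed, after that translation $\mu\le\HH^3\res\CC$, and the two measures agree on balls centered on $\Sigma$, so they are equal. For the rest of the section we assume, for a contradiction, that
\begin{equation}\label{contra}
\text{no translate of $\Sigma$ is contained in $\CC$.}
\end{equation}

Write $z=(y,v)\in\RR^3\times\RR^{d-3}$ and $\kappa=M^{-1/2}$. Then $\Omega=\CC\cap S^{d-1}$ is the union of the spheres $S_j=\{(\kappa\theta,\xi_j):\theta\in S^2\}$. Admissibility gives $\Xi=-\Xi$, and so $\Omega=-\Omega$. Put
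\[
\Lambda_\eps(p)=\pi^{-3/2}\eps^3\int p(\eps z)\,e^{-\eps^2|z|^2}d\mu(z).
\]
If $p$ is a homogeneous polynomial of degree $e$, then $\Lambda_\eps(p)$ is bounded as $\eps\downarrow0$. By Theorem \ref{preiss}(d) we can define numbers $\sigma_r(p)$ by
\begin{equation}\label{sigma}
\Lambda_\eps(p)\sim\sum_{\substack{r\ge0\\ r\equiv e\ (2)}}\frac{\Gamma\big(\frac{3+e-r}2\big)}{\Gamma(\frac32)}\,\sigma_r(p)\,\eps^r,
\end{equation}
and $\sigma_r(p)=0$ for $r\not\equiv e$ (mod $2$). The Gamma factors are finite and non-zero because $3+e-r$ is odd. The identity
\[
\eps\partial_\eps\Lambda_\eps(p)=(3+e)\Lambda_\eps(p)-2\Lambda_\eps(|z|^2p)
\]
shows that the derivative also has an expansion, and it gives $\sigma_r(|z|^2p)=\sigma_r(p)$. Thus $\sigma_r$ is a linear functional, of parity $(-1)^r$, on the space $\mathcal P$ of polynomial functions on $S^{d-1}$. Integration in polar coordinates on $\CC$ gives $\sigma_0=\sigma$. Note that an even or odd element of $\mathcal P$ has a homogeneous representative of every large degree of the same parity.

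For $x\in\RR^d$, $q\ge0$ and even $k\ge0$, set
\[
p^r_q(x)=\sigma_r(\ip x\cdot^q),\qquad
\varrho_r(k)=\prod_{l=0}^{r-1}\frac{k-l}{k+1-2l}.
\]
We have $\varrho_r(k)=0$ exactly when $r>k$, and terms containing such a factor are understood to be zero.

\begin{lemma}\label{hierarchy}
For all $\phi\in\mathcal P$, $N\ge0$ and even $k\ge0$,
\begin{equation}\label{hier}
\sum_{r=0}^N\varrho_r(k)\,\sigma_{N-r}(\phi\,p^r_{k-r})=\frac{\sigma_N(\phi)}{k+1}.
\end{equation}
\end{lemma}

\begin{proof}
For $x\in\Sigma$, \eqref{gauss} reads $\Lambda_\eps(e^{2\eps\ip x\cdot})=e^{\eps^2|x|^2}$. The coefficient of $\eps^k$ gives
\[
\sum_{r=0}^k\frac{2^{k-r}\,\Gamma(\frac{3+k}2-r)}{(k-r)!\,\Gamma(\frac32)}\,p^r_{k-r}(x)=\frac{|x|^k}{(k/2)!}.
\]
Divide by the factor in the term $r=0$, which is $(k+1)/(k/2)!$, and rescale. We get
\[
\sum_{r=0}^k\eps^r\varrho_r(k)\,p^r_{k-r}(x)=\frac{|x|^k}{k+1}\qquad(x\in\eps\Sigma).
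\]
Multiply by a homogeneous $\phi$ of degree $e\equiv N$, apply $\Lambda_\eps$, and take the coefficient of $\eps^N$. Every term carries the same factor $\Gamma(\frac{3+e+k-N}2)$, so we obtain \eqref{hier}. For $e\not\equiv N$ both sides vanish.
\end{proof}

Near $\Omega$ we use coordinates $(\theta,v)$ on $S^{d-1}$, given by $z=(\sqrt{1-|v|^2}\,\theta,v)$. For a field $\psi:\Omega\to\RR^{d-3}$ we write $\partial_\psi=\ip{\psi}{\nabla_v}$ in these coordinates. On $S_j$ this is differentiation along the tangent vector
\begin{equation}\label{vector}
\big(-\kappa^{-1}\ip{\xi_j}\psi\,\theta,\ \psi\big).
\end{equation}
Let $\II_l$ be the set of $p\in\mathcal P$ with $|p|\le C\dist(\cdot,\Omega)^l$ for some $C$. It is stable under taking even and odd parts. The even function $\Delta=\prod_j|v-\xi_j|^2$ is comparable to $\dist(\cdot,\Omega)^2$ on $S^{d-1}$.

\begin{lemma}\label{structure}
There are an integer $m\ge1$ and a field $\psi\in L^2(\sigma;\RR^{d-3})$, with $\psi(-z)=(-1)^{m+1}\psi(z)$, such that:
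\begin{enumerate}
\item[(a)] $\sigma_{2m}(\Delta)>0$, $\sigma_{2m}(p^2)\ge0$ for $p\in\II_1$, and $\sigma_{2m}=0$ on $\II_3$;
\item[(b)] $\sigma_m(p)=\int\partial_\psi p\,d\sigma$ for $p\in\II_1$;
\item[(c)] $\sigma_r=0$ for $0<r<m$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) A homogeneous representative $\tilde\Delta$ of $\Delta$, of degree $e$, is positive off $\CC$. By \eqref{contra}, $\Lambda_\eps(\tilde\Delta)\ge c\eps^{3+e}$ for small $\eps$. Hence $\sigma_r(\Delta)\ne0$ for some $r$. The least such $r$ is even and positive; call it $2m$. Then $\Lambda_\eps(\tilde\Delta(1+|z|^2)^q)=O(\eps^{2m})$ for every $q$.

A homogeneous representative $p$, of large degree, of an element of $\II_2$ satisfies $|p|\le C\tilde\Delta(1+|z|^2)^q$ for some $q$. So $\sigma_r=0$ on $\II_2$ for $r<2m$. If moreover $p\ge0$, then $\sigma_{2m}(p)\ge0$, because the Gamma factor in \eqref{sigma} is positive in large degree. This applies to $\Delta$ and to the even part of the square of any element of $\II_1$. For an element of $\II_3$, the bound on $|p|$ gains a factor $\dist(z,\CC)$. Since $\eps\Sigma\to\CC$, we have $\dist(z,\CC)=o(|z|)$ as $z\to\infty$ in $\Sigma$. So the extra factor is $o(1)(1+|z|)$ uniformly on $\eps\Sigma$, and $\Lambda_\eps(p)=o(\eps^{2m})$.

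(b) Let $\ell\in\II_1$ and $\phi\in\mathcal P$ be homogeneous. We have
\[
\Lambda_\eps(\phi\ell)^2\le\Lambda_\eps(\phi^2)\Lambda_\eps(\ell^2)=O(\eps^{2m}).
\]
Taking $\phi=1$ shows that $\sigma_r=0$ on $\II_1$ for $r<m$. Next, either $\sigma_m(\phi\ell)=0$ by parity, or we can choose representatives with $\deg\ell=\deg\phi+m$. In that case the three Gamma factors agree, and $\sigma_m(\phi\ell)^2\le\sigma(\phi^2)\sigma_{2m}(\ell^2)$. Splitting into even and odd parts, we get $|\sigma_m(\phi\ell)|\le C_\ell\|\phi\|_{L^2(\sigma)}$ for all $\ell\in\II_1$ and $\phi\in\mathcal P$.

Choose polynomials $\ell_1,\dots,\ell_{d-3}$ in $v$ that vanish on $\Xi$ and whose gradients form the standard basis at each point of $\Xi$. Every $p\in\II_1$ equals $\sum\phi_a\ell_a$ modulo $\II_2$, where $(\phi_a)$ is a polynomial field equal to $\nabla_vp$ on $\Omega$. Hence $|\sigma_m(p)|\le C\|\nabla_vp\|_{L^2(\sigma)}$, and the Riesz theorem gives $\psi$. Every polynomial field on $\Omega$ has the form $\nabla_vp$ with $p\in\II_1$. So $\psi$ is unique, and its parity follows from that of $\sigma_m$.

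(c) Let $0<N<m$, and suppose that $\sigma_r=0$ for $0<r<N$. By \eqref{unif}, $p^0_k-\frac1{k+1}\in\II_1$ for even $k$. Thus \eqref{hier} reduces to $\varrho_N(k)\sigma(\phi\,p^N_{k-N})=0$. Together with parity, this says that $\sigma_N$ annihilates $\ip x\cdot^q$ for all $x\in\Omega$ and $q\ge0$. Among homogeneous polynomials of degree $q$, the Fischer orthogonal complement of these functions consists of the polynomials vanishing on $\Omega$. Since $\sigma_N$ annihilates those as well, $\sigma_N=0$.
\end{proof}

We now fix the position of $\mu$. On $\II_1$, the functional $\sigma_1$ is represented by the field $\psi$ if $m=1$, and by the zero field if $m\ge2$. Translating $\mu$ by $u=(u',u'')$ adds $\sigma(\ip u{\nabla p})$ to $\sigma_1(p)$, for homogeneous $p$ vanishing on $\CC$. So it adds to the representing field the $v$-component of $u-\ip uz z$, which is
\begin{equation}\label{transl}
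\psi^u=u''-\ip{u''}{\xi_i}\xi_i-\kappa\ip{u'}\theta\xi_i\qquad\text{on }S_i.
\end{equation}
After a suitable translation, with $m$ and $\psi$ redefined accordingly, we may therefore assume that
\begin{equation}\label{orth}
\text{if $m=1$, then $\psi$ is orthogonal in $L^2(\sigma)$ to every $\psi^u$.}
\end{equation}

\subsection{The linear equation}

\begin{proposition}\label{linear}
We have $\psi\perp\xi_i$ almost everywhere on $S_i$, and $\sigma_m(p)=\int\partial_\psi p\,d\sigma$ for all $p\in\mathcal P$. If $m=1$, then in addition $\psi\perp\spn\Xi$ almost everywhere and $\int\psi\,d\sigma=0$.
\end{proposition}

\begin{proof}
By Lemma \ref{structure}(b), $\sigma_m(p)=\int\partial_\psi p\,d\sigma+\vartheta(p|_\Omega)$, where $\vartheta$ is a linear functional of parity $(-1)^m$. Equation \eqref{hier} with $N=m$ gives
\begin{equation}\label{lin}
\partial_\psi p^0_k+\varrho_m(k)\,p^m_{k-m}=0\qquad\text{almost everywhere on }\Omega,
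\end{equation}
for even $k>m$. We project this equation onto the spherical harmonics of a fixed degree $l$. Let $\psi_j$ be the degree $l$ component of $\psi|_{S_j}$. Let $\vartheta_j$ be the harmonic of degree $l$ such that $\vartheta$ agrees with integration against $\vartheta_j\,d\sigma$ on the harmonics of degree $l$ on $S_j$. All these harmonics will be evaluated at a fixed $\theta\in S^2$. Put
\[
G_{ij}=\ip{\xi_i}{\xi_j},\qquad H_{ij}=\ip{\psi_i}{\xi_j},\qquad\alpha_i=MH_{ii}.
\]

Fix $i$. For $x=(\kappa\theta,\xi_i)$ and $z=(\kappa\theta',\xi_j)$, write $c=\ip\theta{\theta'}$ and $t=\ip xz=G_{ij}+c/M\in I_{ij}$. By \eqref{vector}, the derivative of $t$ along $\psi(x)$ is $\ip{\xi_j-c\xi_i}{\psi(x)}$, and its derivative along $\psi(z)$ is $\ip{\xi_i-c\xi_j}{\psi(z)}$. Define piecewise polynomial functions of $t\in[-1,1]$ by
\[
A=H_{ij}-\frac{c\alpha_i}M,\qquad B=P_l(c)\Big(H_{ji}-\frac{c\alpha_j}M\Big),\qquad\Theta=P_l(c)\,\vartheta_j\qquad\text{on }I_{ij}.
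\]
Their parities are $-1$, $(-1)^{m+1}$ and $(-1)^m$. By the Funk--Hecke formula, the degree $l$ component of \eqref{lin} on $S_i$ is
\begin{equation}\label{lin2}
\int_{-1}^1kt^{k-1}A\,dt+\varrho_m(k)\int_{-1}^1\big((k-m)t^{k-m-1}B+t^{k-m}\Theta\big)dt=0.
\end{equation}

We first let $k\to\infty$. The integrands are even, and up to exponentially small errors only $I_{ii}=[1-2/M,1]$ and its reflection contribute. On $I_{ii}$ we have $A=\alpha_i(1-t)$ and $B=\alpha_i(1-t)P_l(c)$. The function $W=\Theta-dB/dt$ satisfies
\[
W(1)=\vartheta_i+\alpha_i,\qquad W'(1)=(\vartheta_i+2\alpha_i)MP_l'(1).
\]
Integrating by parts in \eqref{lin2}, we get
\[
\frac{\alpha_i}{k+1}+\varrho_m(k)\Big(\frac{W(1)}{k-m+1}-\frac{W'(1)}{k^2}\Big)=O(k^{-3}).
\]
Here $\varrho_m(k)=1+\frac{m(m-3)}{2k}+O(k^{-2})$. The coefficients of $k^{-1}$ and $k^{-2}$ give, in turn,
\begin{equation}\label{local}
\vartheta_i=-2\alpha_i,\qquad m(m-1)\alpha_i=0.
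\end{equation}
Since $i$, $l$ and $\theta$ are arbitrary, this proves the proposition for $m\ge2$.

Let $m=1$. As $\varrho_1(k)=k/(k+1)$, equation \eqref{lin2} says that
\[
\int_{-1}^1\big(g'(tA+B)+g(2A+\Theta)\big)dt=0
\]
for all odd polynomials $g$. By parity it also holds for even ones. Hence $tA+B$ is continuous across the endpoints of the intervals $I_{ij}$, and $(tA+B)'=2A+\Theta$ inside them. Using \eqref{local}, the last equation becomes
\[
MH_{ji}P_l'(c)+\alpha_j\big(P_l(c)-cP_l'(c)\big)=H_{ij}+\alpha_iG_{ij}\qquad(-1<c<1),
\]
for all $i,j$. Let $\psi_i^\top$ be the projection of $\psi_i$ onto $\spn\Xi$. There are three cases.

If $l\ge2$, then $P_l-cP_l'$ has degree $l$ and $P_l'$ has degree $l-1\ge1$. So all $H_{ji}$ vanish, and $\psi_i^\top=0$.

If $l=0$, then $\ip{\psi_i^\top+\alpha_i\xi_i}{\xi_j}=\alpha_j$. So $u''=\psi_i^\top+\alpha_i\xi_i$ does not depend on $i$, and $\psi_i^\top=u''-\ip{u''}{\xi_i}\xi_i$.

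If $l=1$, then $MH_{ji}=H_{ij}+\alpha_iG_{ij}$. Combining this with the equation for $(j,i)$ gives
\[
H_{ij}=\frac{(\alpha_i+M\alpha_j)\,G_{ij}}{M^2-1}.
\]
At an endpoint of $I_{ij}$ we have $c=\pm1$ and $G_{ij}=t-c/M$, and substitution yields
\[
tA+B=\frac{(t^2-1)(\alpha_i+M\alpha_j)}{M^2-1}.
\]
By continuity, $\alpha_j=\alpha_{j'}$ whenever $I_{ij}$ and $I_{ij'}$ are adjacent. So all $\alpha_j$ equal one linear function $\alpha(\theta)$, and $\psi_i^\top=\alpha(\theta)\xi_i/(M-1)$.

Comparing with \eqref{transl}, we see that the projection of $\psi$ onto $\spn\Xi$ is a field $\psi^u$. It vanishes by \eqref{orth}. Then all $\alpha_i$ vanish, and $\vartheta=0$ by \eqref{local}. Finally, \eqref{orth} with $u'=0$ and $u''\perp\Xi$ gives $\int\psi\,d\sigma=0$.
\end{proof}

\subsection{The quadratic equation}

By Proposition \ref{linear} the vector \eqref{vector} is $(0,\psi)$, and from now on we identify it with $\psi$. Put
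\[
g_k=\sigma_{2m}(p^0_k)=\sigma(p^{2m}_k),\qquad h_q=\sigma_m(p^m_q).
\]
Take $N=2m$ and $\phi=1$ in \eqref{hier}. By Lemma \ref{structure}(c), only $r=0,m,2m$ contribute:
\begin{equation}\label{quad}
g_k+\varrho_m(k)h_{k-m}+\varrho_{2m}(k)g_{k-2m}=\frac{g_0}{k+1}\qquad(k\ge0\text{ even}).
\end{equation}
We write $\simeq$ for equality up to $O(\lambda^k)$, for some $\lambda<1$, as $k\to\infty$ through even integers.

\begin{lemma}\label{asymp}
There are $a\in\RR$ and $b>0$ such that
\[
g_k\simeq\frac a{k+1}-\frac b2,\qquad h_{k-m}\simeq(k-m)\int_{1-2/M}^1t^{k-m-1}\beta(t)\,dt.
\]
Here $\beta(t)=\sum_l\|\psi^{(l)}\|^2_{L^2(\sigma)}P_l(1-M(1-t))$, and $\psi^{(l)}$ is the component of $\psi$ of degree $l$ on each sphere.
\end{lemma}

\begin{proof}
For even $k$, \eqref{interval} and $\Xi=-\Xi$ give
\[
p^0_k(y,v)=\frac{\kappa}{(k+1)|y|}\sum_j\big(\ip v{\xi_j}+\kappa|y|\big)^{k+1}.
\]
On $S^{d-1}$ this is a polynomial in $v$ alone. Since $\sigma_{2m}$ vanishes on $\II_3$, its value on a polynomial in $v$ depends only on the $2$-jets at the points of $\Xi$. So we may apply it to any function of $v$ that is smooth near $\Xi$. At $v=\xi_i$, the bases with $j\ne i$ have modulus at most $1-2/M$. Near $\xi_i$, the base with $j=i$ equals $1-D/2$, where $D=\dist(z,\Omega)^2$. Hence the $2$-jet of $p_k^0$ is, up to an exponentially small error, that of
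\[
\frac\kappa{(k+1)|y|}-\frac D2.
\]
This gives the first formula, with $a=\sigma_{2m}(\kappa/|y|)$ and $b=\sigma_{2m}(D)$. For small $c_0>0$, the $2$-jets of $D-c_0\Delta$ on $\Xi$ are positive definite quadratic forms. So they are the jets of a sum of squares of polynomials in $v$ vanishing on $\Xi$. Lemma \ref{structure}(a) then gives $b\ge c_0\sigma_{2m}(\Delta)>0$.

With $t=\ip xz$, Proposition \ref{linear} gives
\begin{equation}\label{hq}
h_q=\iint\Big(qt^{q-1}\ip{\psi(x)}{\psi(z)}+q(q-1)t^{q-2}\ip{\psi(x)}z\ip{\psi(z)}x\Big)d\sigma(x)\,d\sigma(z).
\end{equation}
Let $q=k-m$ and $x\in S_i$. Unless $z\in S_i\cup(-S_i)$, we have $|t|\le1-2/M$. If $z\in S_i\cup(-S_i)$, the second term vanishes, and the two spheres contribute equally by parity. The Funk--Hecke formula now gives the second assertion.
\end{proof}

\begin{lemma}\label{mone}
We have $m=1$, $\|\psi\|_{L^2(\sigma)}^2=b$ and $g_0\le-b/2$.
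\end{lemma}

\begin{proof}
Inserting Lemma \ref{asymp} into \eqref{quad} gives $\int_{1-2/M}^1t^{k-m-1}\beta\,dt\simeq R_1(k)+R_2(k)$, where
\[
R_1(k)=\frac1{(k-m)\varrho_m(k)}\Big(\frac{g_0-a}{k+1}+\frac b2\Big),\qquad
R_2(k)=\frac{\varrho_{2m}(k)}{(k-m)\varrho_m(k)}\Big(\frac b2-\frac a{k-2m+1}\Big).
\]
These are rational functions vanishing at infinity. For large $k$,
\[
\frac1{k-k_0}=\int_0^1t^{k-m-1}t^{m-k_0}dt,\qquad\frac1{(k-k_0)^2}=-\int_0^1t^{k-m-1}t^{m-k_0}\log t\,dt.
\]
By Lemma \ref{classical}(a), the partial fraction expansion of $R_1+R_2$ therefore determines the continuous function $\beta$ near $t=1$. In the cases below the resulting expression is smooth at $1$, so Lemma \ref{classical}(b) gives
\begin{equation}\label{pos}
\beta^{(q)}(1)\ge0\qquad\text{for all }q\ge0.
\end{equation}

Suppose that $m\ge2$. The poles of $R_1$ are simple and lie in $\{0,\dots,m\}$, so $R_1$ contributes a polynomial to $\beta$. On the other hand,
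\[
R_2(k)=\frac{\big(\frac b2(k-2m+1)-a\big)\prod_{l=m+1}^{2m-2}(k-l)}{(k-2m+1)(k-2m-1)\cdots(k-4m+3)}.
\]
The denominator has $m\ge2$ simple roots, all at least $2m-1>m$. Since $b\ne0$, the numerator cancels at most one of them. Hence, near $1$, $\beta$ is a Laurent polynomial containing a negative power of $t$. For large $q$ the most negative power dominates $\beta^{(q)}(1)$, whose sign therefore alternates. This contradicts \eqref{pos}.

So $m=1$. Now $\varrho_1(k)=\varrho_2(k)=k/(k+1)$, and the partial fractions give
\[
\beta(t)=a\log t+b+\Big(g_0-a+\frac b2\Big)(1-t)\qquad\text{near }t=1.
\]
The cases $q=2,3$ of \eqref{pos} force $a=0$. The case $q=1$ then gives $g_0\le-b/2$. Finally, $\|\psi\|^2_{L^2(\sigma)}=\beta(1)=b$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{class}]
By Proposition \ref{cones}, it remains to refute \eqref{contra}. For a continuous function $f$ on $[-1,1]$ put
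\[
\mathcal E(f)=\iint f(\ip xz)\ip{\psi(x)}{\psi(z)}\,d\sigma(x)\,d\sigma(z).
\]
Since $m=1$, Proposition \ref{linear} shows that the second term in \eqref{hq} vanishes identically. So \eqref{quad} becomes
\[
(2q+1)g_{2q}+2q\,g_{2q-2}=g_0-\mathcal E\big((t^{2q})''\big)\qquad(q\ge0).
\]
Let $w_q=\binom{-1/2}q$, so that $(2q+2)w_{q+1}=-(2q+1)w_q$. Multiplying by $w_qs^q$, with $0<s<1$, and summing gives
\[
(1-s)\sum_{q\ge0}(2q+1)w_q\,g_{2q}\,s^q=\frac{g_0}{\sqrt{1+s}}-\mathcal E\big(\partial_t^2(1+st^2)^{-1/2}\big).
\]
Since $a=0$, the numbers $g_{2q}$ tend to $-b/2$ exponentially fast. Also $\sum(2q+1)w_qs^q=(1+s)^{-3/2}$. So the series on the left stays bounded as $s\uparrow1$, and the left side tends to $0$. With $K(t)=(1-2t^2)(1+t^2)^{-5/2}$, Lemma \ref{mone} now gives
\begin{equation}\label{lower}
\mathcal E(K)=-\frac{g_0}{\sqrt2}\ge\frac b{2\sqrt2}.
\end{equation}

We claim that $\frac13\le K(t)+t^2\le1$ on $[-1,1]$. If $t^2\le\frac12$, then $\frac13\le(1+t^2)^{-5/2}\le1$, so $K+t^2$ lies between $(1+t^2)/3$ and $1-t^2$. If $t^2\ge\frac12$, then $0\le(1+t^2)^{-5/2}\le\frac12$, so $K+t^2$ lies between $\frac12$ and $t^2$. This proves the claim.

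We have $\mathcal E(1)=|\int\psi\,d\sigma|^2=0$ and $\mathcal E(t^2)=|\int z\otimes z\otimes\psi\,d\sigma|^2\ge0$. Therefore
\[
\mathcal E(K)\le\mathcal E\big(K+t^2-\tfrac23\big)\le\tfrac13\Big(\int|\psi|\,d\sigma\Big)^2\le\frac b3.
\]
Since $b>0$ and $2\sqrt2<3$, this contradicts \eqref{lower}.

For the last assertion of the theorem, note that $\CC_\Xi$ is smooth away from $0$, and is not a plane when $M\ge2$.
\end{proof}

\section{The general case: a uniform covering of the singular set}\label{general}

Now let $3\le n\le d$. We first prove a uniform version of the uniqueness of tangents. It is a quantitative form of the projection argument behind \cite[Theorem 3.6]{P}. The \emph{oscillation} of a map on a set is the diameter of its image.

\begin{theorem}\label{fluct}
For every $\delta>0$ there is $N_0=N_0(n,d,\delta)$ with the following property. For each $\mu\in\UU$, the half-line $(0,\infty)$ is a union of at most $N_0$ intervals, on each of which $r\mapsto\mu_{0,r}$ has oscillation at most $\delta$.
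\end{theorem}

\begin{proof}
For $\nu\in\UU$ let
\[
F_\nu(x)=(2\pi)^{-n/2}\int e^{\ip xz-|z|^2/2}d\nu(z).
\]
The Taylor coefficients of $F_\nu$ are continuous on $\UU$, and together they determine $\nu$. By compactness there are $k$ and $\delta'>0$ such that two elements of $\UU$ are within $\delta$ of each other whenever their Taylor polynomials of degree $k$ are within $\delta'$ in the Fischer norm. Below, $C$ depends only on $n,d,k$.

Let $f_r$ and $e$ be the Taylor polynomials of degree $k$ of $F_{\mu_{0,r}}$ and of $\exp(|x|^2/2)$. Differentiating the moments gives
\begin{equation}\label{lip}
\|r\partial_rf_r\|\le C.
\end{equation}
For polynomials $p$ of degree at most $k$, set
\[
Q_r(p)=\int\frac{p(z)^2}{|z|^{n+2k+1}}\,d\mu_{0,r}(z),\qquad J_r=\{p:Q_r(p)<\infty\}.
\]
By \eqref{gauss}, $F_{\mu_{0,r}}(x)=\exp(|x|^2/2)$ on $\supp\mu_{0,r}$. So $|e-f_r|\le C\min(|z|^{k+1},|z|^k)$ there. Moreover $(p,f_r)=(2\pi)^{-n/2}\int p\exp(-|z|^2/2)\,d\mu_{0,r}$. These two facts give
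\begin{equation}\label{two}
Q_r(e-f_r)\le C,\qquad(p,f_r)^2\le CQ_r(p).
\end{equation}

Let $p_i$ be a Fischer orthonormal basis of $J_r$ that diagonalizes $Q_r$, with eigenvalues $\lambda_i(r)\ge0$ in increasing order. Let $u_r$ minimize $\|e-p\|^2+Q_r(p)$ over $p\in J_r$. Its coordinates are $(e,p_i)/(1+\lambda_i)$. By \eqref{two}, $e-f_r\in J_r$, and its coordinates $c_i$ satisfy both $|c_i|\le C\lambda_i^{-1/2}$ and $|c_i-(e,p_i)|\le C\lambda_i^{1/2}$. Hence, for $0<\tau<1$,
\begin{equation}\label{close}
\|e-f_r-u_r\|\le C\sqrt\tau\qquad\text{if no $\lambda_i(r)$ lies in $[\tau,1/\tau]$.}
\end{equation}

Let $(A_rp)(z)=p(rz)$. Then $J_r=A_rJ_1$ and $Q_r(A_rp)=r^{2k+1}Q_1(p)$. This has two consequences.

First, $r^{2k}/\|A_rp\|^2$ is non-decreasing in $r$. By the min-max principle, so is $\lambda_i(r)/r$. The scales excluded in \eqref{close} therefore lie in at most $C$ intervals of the form $[s,s\tau^{-2}]$.

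Second, $A_r^{-1}u_r\in J_1$ solves an invertible linear system of bounded size whose entries are polynomials in $r$ of degree at most $2k+1$. So the coefficients of $u_r$ are rational functions of $r$ of degree at most $C$, and each has at most $C$ intervals of monotonicity. Since $\|u_r\|\le\|e\|$, the curve $r\mapsto u_r$ has length at most $C$.

Choose $\tau$ so that the bound in \eqref{close} is at most $\delta'/3$. By \eqref{lip}, each excluded interval splits into boundedly many intervals on which $f_r$ has oscillation at most $\delta'$. The rest of $(0,\infty)$ splits into boundedly many intervals on which $u_r$ has oscillation at most $\delta'/3$. On these, $f_r$ has oscillation at most $\delta'$ by \eqref{close}.
\end{proof}

The next lemma is the usual cone splitting alternative.

\begin{lemma}\label{types}
Let $\eta>0$. Every non-flat $\nu\in\UU$ has an open neighborhood $O\subset\UU$ of one of the following types.
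\begin{enumerate}
\item[(A)] No $\mu\in\UU$ satisfies $\mu_{0,r}\in O$ for all $r\in[\frac12,1]$.
\item[(B)] There is a subspace $L$ with $\dim L\le n-4$ such that $\dist(y,L)\le\frac12$ whenever $\mu\in O$, $y\in\supp\mu$, $|y|=1$ and $\mu_{y,1}\in O$.
\item[(C)] There are a subspace $L$ with $\dim L=n-3$ and $\gamma\in(0,1)$ such that $\dist(y,L)\le\frac1{100}$ whenever $\mu\in O$, $y\in\BB_\mu(\eta,\gamma)$ and $|y|\le1$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $\nu$ is not conical, then $\nu_{0,r}\ne\nu$ for some $r\in[\frac12,1]$, and (A) follows by continuity.

Let $\nu$ be conical, and let $L$ be the group of translations preserving it. This group is dilation invariant, so it is a subspace. Then $\nu$ is the product of Lebesgue measure on $L$ and a conical measure on $L^\perp$, which is $(n-\dim L)$-uniform by \eqref{gauss}. Theorem \ref{preiss}(a) gives $\dim L\le n-3$.

Suppose that $\dim L\le n-4$ and (B) fails for all $O$. Passing to a limit, we find $y\notin L$ with $\nu_{y,1}=\nu$. This contradicts the definition of $L$.

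Suppose that $\dim L=n-3$ and (C) fails for all $O$ and $\gamma$. Passing to a limit, we find $y\in\supp\nu\setminus L$ with $\fl(\nu_{y,r})\ge\eta$ for all $r>0$. But $\supp\nu\setminus L$ is smooth by Theorem \ref{nimer}, a contradiction.
\end{proof}

A set is \emph{$\rho$-separated} if distinct points of it are at distance at least $\rho$.

\begin{theorem}\label{packing}
Let $\eta>0$, $0<\rho\le R$, and let $\mu$ be $n$-uniform in $\RR^d$. Every $\rho$-separated subset of $\{x\in\Sigma:\fl(\mu_{x,\rho})\ge\eta\}$ of diameter at most $R$ has at most $C(n,d,\eta)(R/\rho)^{n-3}$ points.
\end{theorem}

\begin{proof}
By Lemma \ref{gap}, after changing $\eta$ it suffices to treat subsets of $\BB_\mu(\eta,\rho)$. Cover the compact set $\mathcal K=\{\nu\in\UU:\fl(\nu)\ge\eta\}$ by finitely many neighborhoods from Lemma \ref{types}. Let $\gamma\in(0,1)$ be a constant that works for all those of type (C). Choose $\delta>0$ so that every subset of $\mathcal K$ of diameter at most $\delta$ lies in one member of the cover.

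Let $N(x,\rho,R)$ be the least number of intervals needed to cover $[\rho,R]$, if $r\mapsto\mu_{x,r}$ is to have oscillation at most $\delta$ on each. By Theorem \ref{fluct} this number is at most $N_0$. So it suffices to prove the following statement by induction on $j$:
\begin{quote}
There is $C_j=C_j(n,d,\eta)$ such that, if $\rho\le R$, $A\subset\BB_\mu(\eta,\rho)$ is $\rho$-separated, $\diam A\le R$, and $N(x,\rho,R)\le j$ on $A$, then $\#A\le C_j(R/\rho)^{n-3}$.
\end{quote}
For $j=0$ the set $A$ is empty. Let $j\ge1$. For $x\in A$, let $t(x)\in[\rho,R]$ be the least number such that the oscillation on $[t(x),R]$ is at most $\delta$. Discarding the interval that contains $R$ from an optimal cover shows that
\begin{equation}\label{drop}
N(x,\rho,R')\le j-1\qquad\text{if }\rho\le R'<t(x).
\end{equation}
We split $A$ into boundedly many parts. Thus we may assume that $\diam A\le R/21$, that $A$ is $(\rho/\gamma)$-separated, and that a single member $O$ of the cover satisfies
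\begin{equation}\label{inO}
\mu_{x,r}\in O\qquad\text{for all }x\in A,\ t(x)\le r\le R.
\end{equation}

Define a $1$-Lipschitz function on $A$ by
\[
\tau(y)=\min_{x\in A}\max\{t(x),|x-y|\}.
\]
It satisfies $\rho\le\tau\le t$. By the Vitali lemma there are points $y_i\in A$, with $\tau_i=\tau(y_i)$, such that the balls $B(y_i,\tau_i/4)$ cover $A$ and
\begin{equation}\label{vitali}
|y_i-y_l|\ge(\tau_i+\tau_l)/20\qquad(i\ne l).
\end{equation}
On $A\cap B(y_i,\tau_i/4)$ we have $t\ge\tau\ge3\tau_i/4$. If $\tau_i\ge2\rho$, then \eqref{drop} allows us to apply the induction hypothesis to this set with $R'=\tau_i/2$. Otherwise the set has boundedly many points. Hence $\#A\le C\sum_i(\tau_i/\rho)^{n-3}$, and it remains to prove
\begin{equation}\label{sum}
\sum_i\tau_i^{n-3}\le CR^{n-3}.
\end{equation}
Choose $x_i\in A$ with $t(x_i)\le\tau_i$ and $|x_i-y_i|\le\tau_i$. We distinguish the three types of $O$.

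\emph{Type (A).} By \eqref{inO}, $t>R/2$ on $A$. So all $\tau_i$ lie in $(R/2,R]$, and \eqref{vitali} bounds their number.

\emph{Type (B).} Fix $r=2^{-q}R$ with $q\ge0$, and consider the indices with $r/2<\tau_i\le r$. By \eqref{vitali}, a ball of radius $r$ contains $x_i$ for only boundedly many of them. So their number is at most $C\,\#X$, where $X$ is a maximal $r$-separated subset of the corresponding points $x_i$. If $x,x'\in X$ are distinct and $s=|x-x'|$, then $\mu_{x,s},\mu_{x',s}\in O$ by \eqref{inO}. Hence $\dist(x-x',L)\le s/2$. The projections of the points of $X$ onto $L$ are therefore at mutual distance at least $r/2$, and $\#X\le C(R/r)^{n-4}$. These indices contribute at most $CrR^{n-4}$ to \eqref{sum}. Now sum over $q$.

\emph{Type (C).} Let $i\ne l$ and $s=21|y_i-y_l|$. By \eqref{vitali} and the reductions above, $t(x_i)\le s\le R$, $\rho\le\gamma s$, and both $y_i$ and $y_l$ are within $s$ of $x_i$. Applying (C) to $\mu_{x_i,s}\in O$ shows that both points are within $s/100$ of $x_i+L$. If $\pi_L$ is the orthogonal projection onto $L$, it follows that
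\[
|\pi_L(y_i-y_l)|\ge\tfrac12|y_i-y_l|\ge(\tau_i+\tau_l)/40.
\]
So the open balls in $L$ with centers $\pi_Ly_i$ and radii $\tau_i/40$ are disjoint, and they lie in a ball of radius $R$. Comparing $(n-3)$-dimensional volumes gives \eqref{sum}. (When $n=3$, the last display shows that there is at most one index.)
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Lemma \ref{gap}, $\Sing_\mu\subset\BB_\mu(\eta_1,\rho)$ for every $\rho$. Theorem \ref{packing}, applied to a maximal $\rho$-separated subset of $\Sing_\mu\cap B(x,R)$, gives the covering bound. Letting $\rho\to0$ gives the bound on $\HH^{n-3}$.

For rectifiability, take the finite cover of $\mathcal K$ above with $\eta=\eta_1$. Since $\mu_{x,r}\to\mu^x\in\mathcal K$ at each singular point, $\Sing_\mu$ is the union of the countably many sets
\[
\{x\in\Sing_\mu:\mu_{x,r}\in O\text{ for all }r\le1/q\},
\]
where $O$ is a member of the cover and $q\ge1$ is an integer. If such a set is non-empty, then $O$ has type (B) or (C). In either case, two points of the set with $|x-x'|\le1/q$ satisfy $\dist(x-x',L)\le|x-x'|/2$. So the set is locally contained in a Lipschitz graph over $L$, and $\dim L\le n-3$.
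\end{proof}

\begin{proof}[Proof of Corollary \ref{aod}]
We use the following compactness property \cite{KT,L}. If $x_j\in\supp\mu$ is bounded and $r_j\to0$, then a subsequence of $\mu_{x_j,r_j}$ converges to an element of $\UU$, and the supports converge as well.

Let $S\subset\Sing_\mu$ be bounded. Each $x\in S$ has a non-flat tangent $\nu\in\UU$, and $\nu^\infty$ is also a tangent at $x$. So $\limsup_{r\to0}\fl(\mu_{x,r})>\eta_0$. The proof of Lemma \ref{gap}, applied to $\mu$ at points $x_j\in S$ and scales $r_j\to0$, then gives $\eta,r_0>0$ such that $\fl(\mu_{x,r})\ge\eta$ for all $x\in S$ and $r\le r_0$.

Fix $\lambda\in(0,1)$. Suppose that $x_j\in S$, $r_j\to0$ and $\mu_{x_j,r_j}\to\nu$. After rescaling, $\lambda r_j$-separated subsets of $S\cap B(x_j,r_j)$ subconverge to $\lambda$-separated subsets of $\BB_\nu(\eta,\lambda)\cap\overline{B(0,1)}$. By Theorem \ref{packing} it follows that, for all small $r$ and all $x\in S$, the set $S\cap B(x,r)$ is covered by $C\lambda^{3-n}$ balls of radius $\lambda r$ centered on $S$. Here $C$ does not depend on $\lambda$. Iterating, we see that the upper Minkowski dimension of $S$ is at most $n-3+\log C/\log(1/\lambda)$. Let $\lambda\to0$.
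\end{proof}

\end{document}
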